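\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\ex}{ex}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[The growth of $\SL(3,\Z)$]{Counting words, counting incidences, and the purely exponential growth of $\SL(3,\Z)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that for every finite generating set of $\SL(3,\Z)$, or of a Zariski dense subgroup of it, the number of elements of word length $n$ lies between $e^{\delta n}$ and a constant multiple of $e^{\delta n}$, where $\delta$ is the growth rate. The corresponding statement for lattices over non-archimedean fields is false.

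We also compare the two usual ways of choosing a random matrix. Apart from an exponentially small fraction, the matrices of a given word length are exponentially sparse among the matrices of the same size.
\end{abstract}

\maketitle

\section*{Introduction}

The subject of this paper is a counting question:

\begin{quotation}
Given a finite generating set of $\SL(3,\Z)$, how many matrices have word length $n$?
\end{quotation}

The question is suggested by Rivin's study of random elements of lattices \cite{Riv}. There a random element is read off a walk on a finite graph, and by Perron--Frobenius theory the number of walks of length $n$ is comparable to an exponential in $n$. Rivin observes that one would also like to count the group elements in a ball, and that the relation between the length of a matrix and its size is not understood.

Throughout, $\Gamma$ is a subgroup of $\SL(3,\Z)$ which is Zariski dense in $\SL_3$, and $S$ is a finite symmetric generating set of $\Gamma$. We write $|\gamma|$ for word length, $S_n$ and $B_n$ for the sphere and the ball of radius $n$, and $\delta=\lim\frac1n\log|S_n|$. By the Tits alternative, $\delta>0$.

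\begin{main}\label{A}
There is a constant $C$ such that for all $n$
\[
e^{\delta n}\le |S_n|\le |B_n|\le Ce^{\delta n}.
\]
\end{main}

One says that $\Gamma$ has \emph{purely exponential growth}. It follows that independent uniform elements $g\in S_m$, $h\in S_n$ satisfy $|gh|=m+n$ with probability bounded away from zero. It also follows that the uniform measure on $S_{m+n}$ is at most a constant times the law of $gh$. So spheres have the same approximate independence as walks on a graph.

For hyperbolic groups, purely exponential growth is a theorem of Coornaert \cite{Coo}. Yang \cite{Yang} extended it to Cayley graphs with a strongly contracting element. Lattices of higher rank have no such elements, and $\SL(3,\Z)$ is not automatic \cite{Ep}. Moreover, flats can produce an extra polynomial factor. The spheres of $F_2\times F_2$ have order $n3^n$ for the usual generators. The lattices of \cite{CMSZ}, which act simply transitively on the vertices of the building of $\mathrm{PGL}_3$ over a non-archimedean field, have spheres of order $nq^{2n}$. To our knowledge, the order of magnitude of $|S_n|$ was not known for any generating set of any lattice in a simple real Lie group of higher rank.

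A step in the proof concerns length and size. There are $T^{2+o(1)}$ matrices in $\SL(3,\Z)$ with $\|\gamma\|\|\gamma^{-1}\|\le T$. The next result says that a sphere is always far from filling such a set.

\begin{main}\label{B}
There are $c,C>0$ such that all but a fraction $Ce^{-cn}$ of the elements $\gamma\in S_n$ satisfy
\[
\bigl(\|\gamma\|\,\|\gamma^{-1}\|\bigr)^2\ge e^{(\delta+c)n}.
\]
\end{main}

The argument runs as follows. Sections \ref{gen}--\ref{sph} collect the tools. If Theorem \ref{A} fails, then many matrices are spelled by two typical words which run through the same flat far from each other. In Section \ref{two} we show, using an incidence theorem of Shmerkin and Wang \cite{SW}, that such words have the largest entropy their size permits. This contradicts Theorem \ref{B}. The step is a finitary relative of the high entropy method of Einsiedler and Katok \cite{EK}.

Theorem \ref{B} is proved in Section \ref{size}, by inserting into a typical word a subword so rare that its position can be recovered from the product. An auxiliary non-concentration estimate, used in both sections, is proved independently in Section \ref{nc}. The idea of gaining elements by insertion comes from the theory of growth tightness \cite{AL}. It also underlies the work of Choi \cite{Choi} and of Ding and Yang \cite{DY} on Rivin's question for balls in mapping class groups.

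Our proof uses rank two, and we make no claim about $\SL(d,\Z)$ for $d\ge4$.

\section{Generalities on words and singular values}\label{gen}

Put $G=\SL(3,\R)$ and $\Lambda=\SL(3,\Z)$. The positive constants $c,C$ may change from line to line. For $A\subset\Gamma$ put
\[
w(A)=\sum_{\gamma\in A}e^{-\delta|\gamma|},\qquad a_n=w(S_n).
\]
We identify an element of $\Gamma$ with its \emph{normal form}, the lexicographically first of its shortest words. Subwords of normal forms are normal forms. Hence $a_{m+n}\le a_ma_n$ and $a_n\ge1$. Theorem \ref{A} says that $a_n$ is bounded.

For $y\in\R^3$ with $y_1+y_2+y_3=0$, let $e^y$ be the diagonal matrix with entries $e^{y_i}$. We use the coordinates $(\alpha,\beta)=(y_1-y_2,\,y_2-y_3)$, ordered componentwise, and put $\sigma=\alpha+\beta$. For every $g\in G$ fix a singular value decomposition $g=ke^{\kappa(g)}k'$, with $k,k'\in\mathrm{SO}(3)$ and $\kappa(g)\ge0$. We write $\alpha(g)$ for $\alpha(\kappa(g))$, and so on, so that $\sigma(g)=\log(\|g\|\|g^{-1}\|)$. Put
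\[
g[y]=ke^y,\qquad d(g,h)=\sigma(g^{-1}h),\qquad D(g,h)=\sigma(g)+\sigma(h)-\sigma(gh).
\]
Then $d$ is a proper left-invariant pseudometric, and $\kappa$ is Lipschitz for it.

\emph{Points} and \emph{lines} are those of the real projective plane, and $p(g)$ is the point $k\be_1$. A vector $v$ \emph{in the frame} $g$ is $g^{-1}v$. A \emph{box} is the set of $g$ for which $\kappa(g)$ lies in a given square of the unit grid.

Our setting has two symmetries. \emph{Duality}, $\gamma\mapsto(\gamma^{-1})^t$, exchanges points with lines and $\alpha$ with $\beta$. \emph{Reversal}, $\gamma\mapsto\gamma^{-1}$, reads words backwards. The reversed normal forms are again closed under subwords, which is all we use about them.

\begin{lemma}\label{basic}
\begin{enumerate}
\item For $g,h\in G$, both $|\kappa(gh)-\kappa(g)-\kappa(h)|$ and $d\bigl(g,(gh)[\kappa(g)]\bigr)$ are $O(1+D(g,h))$.
\item If $y\le y'\le y''$, and $e^{-y}be^y$ and $e^{-y''}be^{y''}$ have norm at most $R$, then $\|e^{-y'}be^{y'}\|\le3R$.
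\item There is a finite set $T\subset\Gamma$ with the following property. For all $g,h\in G$ and all points $p,q$, some $t\in T$ satisfies $\sigma(gth)\ge\sigma(g)+\sigma(h)-C$ and $tp\ne q$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) With $D=D(g,h)$ we have $\|gh\|\ge e^{-D}\|g\|\|h\|$, and likewise for the inverses. This gives the first bound. For the second we may assume $gh=e^{\kappa(gh)}$. Let $m=e^{-\kappa(g)}g$ have rows $m_1,m_2,m_3$. Clearly $|m_1|\le1$, and $g=(gh)h^{-1}$ gives $|m_3|\le e^D$. In the same way the third and first columns of $m^{-1}$, which are $m_1\times m_2$ and $m_2\times m_3$, have norms at most $1$ and $e^D$. Their cross product is $m_2$. So $\|m\|\le2e^D$.

(2) The modulus of each entry of $e^{-y}be^y$ is monotone in $y$.

(3) Let $b=k'_gtk_h$. Then $\sigma(gth)\ge\sigma(g)+\sigma(h)+\log|b_{11}(b^{-1})_{33}|$. The conditions $b_{11}(b^{-1})_{33}\neq0$ and $tp\neq q$ define a nonempty Zariski open set of $t$. They are also open in $(k'_g,k_h,p,q)$, which ranges over a compact space.
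\end{proof}

Choose such a $t$ for each pair and write $g*h=gth$. This is Quint's generic product \cite{Q}, which goes back to \cite{AMS}. By part (1) and discreteness we have the following.

\begin{fact}\label{decode}
We have $\kappa(g*h)=\kappa(g)+\kappa(h)+O(1)$. Given $g*h$ and the box of $g$, there are $O(1)$ possibilities for the pair $(g,h)\in\Gamma^2$.
\end{fact}

\begin{lemma}\label{poly}
Every box $Z$ satisfies $w(Z\cap\Gamma)\le C$. Hence $a_n\le w(B_n)\le Cn^2$ for $n\geq1$.
\end{lemma}

\begin{proof}
Multiply $Z\cap\Gamma$ by itself $k$ times with $*$, keeping the heaviest box at each stage. The result has weight at least $(w(Z\cap\Gamma)/C)^k$. It lies in a ball of radius $O_Z(k)$, which has weight $e^{o(k)}$. Finally, $B_n$ meets $O(n^2)$ boxes.
\end{proof}

We write $H$ for Shannon entropy. For a probability measure $\mu$ and a positive weight $W$ on a finite set $\Omega$, Jensen's inequality gives
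\begin{equation}\label{gibbs}
H(\mu)+\int\log W\,d\mu\le\log W(\Omega).
\end{equation}

\begin{lemma}\label{heavy}
Suppose that the left side of \eqref{gibbs} is nonnegative and that $W(\Omega)\le M$. If $\mu(F)\ge1-\eta\ge\frac12$, then $W(F)\ge\frac14M^{-2\eta}$.
\end{lemma}

\begin{proof}
Apply \eqref{gibbs} on $F$ and on its complement. This gives $0\le\log2+\mu(F)\log W(F)+\eta\log M$.
\end{proof}

\section{Counting lattice points}\label{lat}

Let $Q_R=\{x\in G:\sigma(x)\le R\}$, where $R\ge10$ is fixed. For $\gamma\in\Lambda$ let $y\ge0$ be the lower corner of the square containing $\kappa(\gamma)$, and put
\[
O_R(\gamma)=\{x\in Q_R:\gamma^{-1}xe^y\in Q_R\}.
\]
Up to a rotation and a change of constants, this is the set of bounded matrices whose entries below the diagonal are $O(e^{-\alpha})$, $O(e^{-\beta})$ and $O(e^{-\alpha-\beta})$. So $\vol O_R(\gamma)\asymp e^{-2\sigma(\gamma)}$. As $\gamma$ ranges over a box $Z$ these sets have bounded overlap. Therefore
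\begin{equation}\label{count}
\sum_{\gamma\in Z\cap\Lambda}e^{-2\sigma(\gamma)}\le C.
\end{equation}

\begin{fact}[Exponential mixing, see {\cite[\S3]{KM}}]
For smooth compactly supported functions $\phi,\psi$ on the probability space $\Lambda\backslash G$, and a suitable Sobolev norm,
\[
\Bigl|\int\phi(xg)\psi(x)\,dx-\int\phi\int\psi\Bigr|\le Ce^{-c\sigma(g)}\|\phi\|\|\psi\|.
\]
\end{fact}

Let $U_\eta$ be the $\eta$-ball about the identity for a left-invariant Riemannian metric on $G$, with $0<\eta\le1$. Smoothing an indicator function gives, for $E\subset Q_R$,
\begin{equation}\label{mix}
\vol(\Lambda Eg\cap\Lambda E)\le C\vol(EU_\eta)^2+C\eta^{-C}e^{-c\sigma(g)}.
\end{equation}

\section{Counting incidences}\label{inc}

\begin{lemma}\label{kst}
Let $\rho$ be small. Consider a list of at most $N_1$ points and a list of at most $N_2$ lines. Suppose each point is within $\rho$ of at most $\theta N_1$ of the points, and each line is within $\rho$ of at most $\theta N_2$ of the lines. Then at most $\sqrt{2\theta}\,N_1N_2$ point--line pairs are at distance at most $\rho^3$.
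\end{lemma}

\begin{proof}
Count the triples consisting of a point and two lines $\rho^3$-close to it. Either the lines are within $\rho$ of each other, or they confine the point to a set of diameter $O(\rho^2)$. Each case gives at most $\theta N_1N_2^2$ triples. Now apply Cauchy--Schwarz.
\end{proof}

The next theorem extends Bourgain's projection theorem \cite{Bou}. A finite $\rho$-separated set is an \emph{$(s,K)$-set} if every ball of radius $\rho'\ge\rho$ contains at most a fraction $K\rho'^s$ of it.

\begin{theorem}[Shmerkin and Wang {\cite[Corollary 2.6, Theorem 1.5]{SW}}]\label{sw}
Let $0<s,u<1$, and let $\mathcal P$ be a $\rho$-separated subset of the unit disc. For each $p\in\mathcal P$ let $\mathcal T(p)$ be an $(s,K)$-set of at least $M$ dyadic $\rho$-tubes through $p$, and put $\mathcal T=\bigcup\mathcal T(p)$.
\begin{enumerate}
\item $|\mathcal T|\ge cK^{-1/s}M|\mathcal P|^{1/2}$.
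\item There are $\eps,\eta>0$, depending only on $s$ and $u$, with the following property. Suppose that $\rho$ is small, that $K\le\rho^{-\eps}$, and that no ball of radius $\rho|\mathcal P|^{1/2}$ contains more than $\rho^u|\mathcal P|$ points of $\mathcal P$. Then $|\mathcal T|\ge\rho^{-\eta}M|\mathcal P|^{1/2}$.
\end{enumerate}
\end{theorem}

We need this in terms of entropy.

\begin{corollary}\label{ent}
For a sequence $r\to\infty$, let $(p,L)$ be a random incident point and line, each rounded to precision $e^{-r}$. Suppose that for every line $\hat L$ which is a function of $p$, and all $0\le s\le r$,
\[
\Pr\bigl(\dist(L,\hat L)\le e^{-s}\bigr)\le e^{-cs+o(r)}.
\]
\begin{enumerate}
\item Then $2H(p\mid L)\le H(p)+o(r)$.
\item Suppose also that $p$ lies in any given ball of radius $e^{-s}$ with probability at most $e^{-cs+o(r)}$. If $2H(p\mid L)=H(p)+o(r)$, then $H(p)=2r+o(r)$.
\end{enumerate}
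\end{corollary}

\begin{proof}
Apply Markov's inequality for each integer $s\le r$. After discarding values of $p$ of total probability $o(1)$, the law of $L$ given $p$ puts mass at most $e^{-cs+o(r)}$ on every ball of radius $e^{-s}$.

Sort the pairs into classes according to one of finitely many affine charts and the integer parts $I_1,I_2,I_{12}$ of $-\log\Pr(p)$, $-\log\Pr(L)$, $-\log\Pr(p,L)$. Outside an event of probability $o(1)$, these integers are at most $10r$ and the class has probability at least $r^{-4}$.

For such a class let $\mathcal P$ consist of those $p$ given which the class has probability at least $r^{-4}/2$. Let $\mathcal T(p)$ consist of the lines paired with $p$ in the class. Then $|\mathcal P|=e^{I_1+o(r)}$ and $|\mathcal T|\le e^{I_2+o(r)}$. Each $\mathcal T(p)$ is a $(c,e^{o(r)})$-set of size $e^{I_{12}-I_1+o(r)}$. Theorem \ref{sw}(1) gives
\[
I_{12}-I_2\le I_1/2+o(r),
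\]
and averaging proves (1).

Under the extra hypothesis, Theorem \ref{sw}(2) improves this inequality by $\eta(\theta)r$ whenever $I_1\le(2-\theta)r$. So equality forces that event to have probability $o(1)$, for every $\theta>0$.
\end{proof}

\section{Random elements of a sphere}\label{sph}

The following estimate is proved in Section \ref{nc}.

\begin{theorem}\label{nonc}
There are $K,C,c>0$ such that for $u$ uniform in $S_\ell$, every unit vector $v$ and every unit covector $f$,
\[
\Pr\bigl(|f(uv)|\le e^{-K\ell}\bigr)\le Ce^{-c\ell}.
\]
\end{theorem}

\begin{corollary}\label{straight}
For $u$ uniform in $S_\ell$ and all $g,h\in G$, we have $D(g,uh)\le C\ell$ with probability at least $1-Ce^{-c\ell}$.
\end{corollary}

\begin{proof}
We have $\|guh\|\ge\|g\|\|h\|\,|f(uv)|$ for suitable singular vectors $f$ of $g$ and $v$ of $h$. The same holds for the inverses.
\end{proof}

\section{Two words with the same product}\label{two}

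In this section we deduce Theorem \ref{A} from Theorems \ref{B} and \ref{nonc}. Suppose that $a_n$ is unbounded.

\subsection{Finding the two words}

Put $A_n=\max_{i\le n}a_i$. Since $A_n\to\infty$ and $A_n\le Cn^2$, we have $A_{3n}\le A_n^{3/2}$ for infinitely many $n$. So there are arbitrarily large $m$ with $a_m=A_m$ and $A_{3m}\le a_m^{3/2}$.

The map $(g,h)\mapsto g*h$ sends $S_m\times S_m$ into a ball with at most $Ca_m^{3/2}e^{2\delta m}$ elements. Hence at least half of the pairs lie in fibres of size at least $ca_m^{1/2}$. By Fact \ref{decode}, a pair in a large fibre of size $N$ has a partner $(g',h')$ in that fibre with $|\kappa(g')-\kappa(g)|\ge c\sqrt N$.

Let $\nu\in\Z^2$ be the displacement from the box of $g$ to that of $g'$. Since $\sum_{\nu\ne0}|\nu|^{-3}$ converges, one value of $\nu$ occurs for a fraction at least $c|\nu|^{-3}$ of all pairs. Let $\Omega$ be the set of these pairs, with the uniform measure, and put $j=|\nu|$. Then:
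\begin{itemize}
\item $j\to\infty$ and $A_m\le Cj^4$;
\item the product $\gamma=g*h$ is at most $Cj^2$-to-one on $\Omega$;
\item the partner map is boundedly many-to-one on $\Omega$.
\end{itemize}

All asymptotic notation below refers to $j\to\infty$. We shall pass to subsequences, and finitely many times \emph{shrink} $\Omega$ to a subset of density $j^{-O(1)}$.

First shrink $\Omega$ so that $t$ and $t'$ are constant in $\gamma=gth=g't'h'$. Counting $t$ and $t'$ as single letters, we have two words of length $2m+1$ for $\gamma$. What follows applies to both words. Since $A_m\le Cj^4$, we have:

\begin{quote}
$(\dagger)$ Cut the word around $t$ and at a bounded number of other prescribed places. The joint law of the pieces is at most $j^{O(1)}$ times the product of the uniform measures on the corresponding spheres.
\end{quote}

Write $\gamma=g_ih_i$ for the cut after $i$ letters. Then $g_i$ takes at most $j^{O(1)}e^{\delta i}$ values, and similarly for $h_i$. Also $H(\gamma)=2\delta m+O(\log j)$. Hence
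\begin{equation}\label{add}
H(g_i)=\delta i+O(\log j),\qquad H(g_i)+H(h_i)=H(\gamma)+O(\log j).
\end{equation}

Next, for any line $\hat L$ depending only on $g_i$, and any $s\ge0$,
\begin{equation}\label{frost}
\Pr\bigl(\alpha(h_i)\ge s,\ \dist(p(h_i),\hat L)\le e^{-s}\bigr)\le j^{O(1)}e^{-cs}.
\end{equation}
To see this, take $\ell=\lfloor s/C'\rfloor$ with $C'$ large. Write $h_i=buh''$, where $b$ has at most $\ell+1$ letters and $u$ consists of $\ell$ letters avoiding $t$. On the event in question $p(h_i)$ is within $e^{-s+O(\ell)}$ of $bu\,p(h'')$. Now apply $(\dagger)$, and Theorem \ref{nonc} to $u$.

We shall only look at $j^{O(1)}$ letters around $t$. Let $V_n=\{u\in S_n:\alpha(u)\le j^2\}$, and let $J\le m/3$. The map $(u,u')\mapsto u*u'^{-1}$ is $O(j^4)$-to-one on pairs from $\bigcup_{n\le J}V_n$, because the product determines $\kappa(u)$ up to $O(j^2)$. So
\[
\Bigl(\sum_{n\le J}w(V_n)\Bigr)^2\le Cj^4JA_m\le Cj^8J,
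\]
and $w(V_n)\le Cj^4J^{-1/2}$ for some $n\le J$.

Take $J$ to be a large fixed power of $j$. By $(\dagger)$, we can shrink $\Omega$ so that the four subwords of length $n$ adjacent to $t$ or $t'$ avoid $V_n\cup V_n^{-1}$. These subwords then have $\alpha,\beta>j^2$. If our power of $j$ exceeds $m/3$, we put $n=m$ instead. In either case, call the times $m-n\le i\le m+1+n$ \emph{admissible}. Their number lies between $cj$ and $j^{O(1)}$.

Now use $(\dagger)$ and Corollary \ref{straight} with $\ell=\lceil\sqrt j\rceil$. We can shrink $\Omega$ so that $D(g_i,h_i)$ and $D(g_i,g_i^{-1}g_{i'})$ are $O(\sqrt j)$ for all admissible $i\le i'$. By Lemma \ref{basic}(1), on the admissible range:
\begin{itemize}
\item $d(g_i,\gamma[\kappa(g_i)])=o(j)$;
\item the path $i\mapsto\kappa(g_i)$ has bounded steps and, up to $o(j)$, increases and stays between $0$ and $\kappa(\gamma)$;
\item this path either runs from $0$ to $\kappa(\gamma)$, or extends at least $j^2/2$ to each side of $\kappa(g)$ in both coordinates.
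\end{itemize}

\subsection{Entropy in the flat}

A \emph{location} is a random point $y$ with $0\le y\le\kappa(\gamma)$ up to $o(j)$, which differs from the corner of the square containing $\kappa(g)$ by a non-random vector. A location is a \emph{cut} of one of the words if it equals $\kappa(g_i)+o(j)$ for a non-random admissible $i$. If an admissible time $i$ is chosen by any rule, then after shrinking $\Omega$ it is constant and gives a cut.

Fix a maximal $1$-separated set in $(G,d)$. For a location $y$, let $P(y)$ and $F(y)$ be points of this set nearest to $\gamma[y]$ and to $\gamma^{-1}\gamma[y]$. They record the same place, seen from the two ends of the word, and reversal exchanges them. Put
\[
\Phi(y)=H(P(y)),\qquad\Psi(y)=H(F(y)).
\]
We say that one random variable \emph{determines} another if it leaves $e^{o(j)}$ possibilities for it. We write $\approx$, $\lesssim$, $\gtrsim$ for relations which hold up to $o(j)$.

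If $y\le z$, then $P(z)$ determines the box of $g$, and hence $P(y)$ by Lemma \ref{basic}(2). Conversely, by a volume count, $P(y)$ leaves $O(e^{2\sigma(z-y)})$ possibilities for $P(z)$. So
\begin{equation}\label{lip}
0\lesssim\Phi(z)-\Phi(y)\lesssim2\sigma(z-y).
\end{equation}
At a cut, $P(y)$ and $g_i$ determine each other, and so do $F(y)$ and $h_i$. By \eqref{add},
\begin{equation}\label{cut}
\Phi(y)\approx\delta i,\qquad\Phi(y)+\Psi(y)\approx H(\gamma)\qquad\text{at a cut.}
\end{equation}

Choose a cut of the first word with $\sigma(g_i)\approx\sigma(g')$. If $\kappa(g_i)\approx\kappa(g')$, then \eqref{cut} gives $i\approx m$. This would give $\kappa(g)\approx\kappa(g')$, which is false. So, after exchanging the words if necessary, there are cuts $x$ of the first word and $x'$ of the second with
\[
x'=x+(a,-a),\qquad a\asymp j.
\]
Any such pair spans a \emph{square}, whose other corners are the locations
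\[
y_0=x-(0,a),\qquad y_1=x+(a,0).
\]
Duality exchanges $x$ with $x'$, and reversal exchanges $y_0$ with $y_1$.

\begin{theorem}\label{square}
In every square, $\Phi(y_1)-\Phi(x)\approx\Phi(x)-\Phi(y_0)\approx2a$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{A}]
Let $\ell=\lfloor\eps a\rfloor$, with $\eps$ small and fixed. Choose an admissible interval of $\ell$ letters in the first word, avoiding $t$ and within $3\ell$ of the time of $x$. Let $z\le\bar z$ be the cuts at its ends. Choose also cuts of the second word with the same values of $\sigma$. By monotonicity, each of $z,\bar z$ plays the role of $x$ in a square of side $a+O(\eps a)$.

The location $y=(\alpha(\bar z),\beta(z))$ lies on a side of each of these squares. By Theorem \ref{square}, the upper bound in \eqref{lip} is attained from $z$ to $y$ and from $y$ to $\bar z$. So
\[
\delta\ell\approx\Phi(\bar z)-\Phi(z)\approx2\sigma(\bar z-z).
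\]
The subword $u\in S_\ell$ in our interval therefore always has $2\sigma(u)=\delta\ell+o(\ell)$. By $(\dagger)$ it takes at least $\ell^{-O(1)}|S_\ell|$ values. This contradicts Theorem \ref{B}.
\end{proof}

\subsection{Proof of Theorem \ref{square}}

Let $p_y$ and $l_y$ be the point $\gamma[y]\be_1$ and the line $\gamma[y]\langle\be_1,\be_2\rangle$, in the frame $P(y)$. Given $P(y)$, and up to boundedly many possibilities, knowing
\begin{equation}\label{dict}
P(y+(s,0)),\qquad P(y+(0,s)),\qquad P(y+(s,-s))
\end{equation}
is the same as knowing, to precision $e^{-s}$ in that frame, the point $p_y$, the line $l_y$, and the line $\gamma[y]\langle\be_1,\be_3\rangle$ respectively. Indeed, let $b$ be bounded and let $z$ be one of the three displacements. Then $e^{-z}be^z$ is bounded exactly when $(b_{21},b_{31})$, $(b_{31},b_{32})$, or $(b_{21},b_{23})$, respectively, is $O(e^{-s})$.

\begin{lemma}\label{guess}
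Let $y$, $y+(s,0)$ and $y+(0,s')$ lie in the square, with $s,s'\ge0$. If $\hat p$ is a function of $P(y)$ and $P(y+(0,s'))$, then
\[
\Pr\bigl(\dist(p_y,\hat p)\le e^{-s}\bigr)\le e^{-cs+o(j)}.
\]
The dual and reversed statements also hold.
\end{lemma}

\begin{proof}
At some admissible time $i$, not earlier than that of $x$, the point $z=\kappa(g_i)$ of the first word has $\alpha(z)\approx\alpha(y)$. Then $z\gtrsim y+(0,s')$. Split the event into $e^{o(j)}$ pieces, on each of which $i$ is constant and $y$, $P(y)$, $P(y+(0,s'))$ are functions of $g_i$.

Take two outcomes $\gamma,\tilde\gamma$ in one piece, with the same $g_i$. By \eqref{dict}, their frames at $y+(s,0)$ are a bounded distance apart. So the matrix $b=\gamma[z]^{-1}\tilde\gamma[z]$, which has norm $e^{o(j)}$, satisfies $|b_{21}|\le e^{-s+o(j)}$. In the frame $g_i$, the point $\tilde\gamma[z]\be_1$ is thus within $e^{-s+o(j)}$ of the line $\gamma[z]\langle\be_1,\be_3\rangle$. This point is also within $e^{-s+o(j)}$ of $p(\tilde h_i)$, since
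\[
\tilde h_i=(g_i^{-1}\tilde\gamma[z])\,e^{\kappa(\tilde\gamma)-z}k',\qquad\alpha(\kappa(\tilde\gamma)-z)\gtrsim s.
\]
Fix one outcome $\gamma$ for each value of $g_i$, and apply \eqref{frost}.
\end{proof}

The next lemma holds because the square stays out of the cusp.

\begin{lemma}\label{cusp}
For $y=y_0$ and $y=y_1$ we have $\Phi(y)+\Psi(y)\gtrsim H(\gamma)$.
\end{lemma}

\begin{proof}
Let $\Delta\ge0$ be least such that all nonzero integer vectors and covectors have norm at least $e^{-\Delta}$ in the frame $\gamma[y]$. Then $\Delta=O(j)$. In this frame $\Z^3$ has a basis of vectors of norm $e^{O(1+\Delta)}$, and it has $e^{O(1+\Delta)}$ vectors of such norm. So only $e^{O(1+\Delta)}$ elements of $\Lambda$ move $\gamma[y]$ a bounded distance. Since $d(\gamma F(y),P(y))=O(1)$, it suffices to show that $\Delta$ has expectation $o(j)$.

Suppose not. By duality, we may assume that with probability at least some $\eps>0$ we have $\Delta\ge\eps j$, attained by a vector $v$. An integer vector $v'$ not parallel to $v$ has norm at least $1$, because $v\times v'$ is an integer covector.

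Let $s=\eta j$ with $\eta$ sufficiently small. Take locations $y^-$ and $y^+=y^-+(3s,3s)$ in the square, one of which is $y$. At both, $\pm v$ is the shortest vector by a large factor. So $\pm v$ is a function of $P(y^-)$, and $\pm\gamma^{-1}v$ is a function of $F(y^+)$.

Let $v$ have coordinates $v_1,v_2,v_3$ in the frame $\gamma[y^-]$, and suppose that $|v_3|\le e^{-2s}|v|$. One possibility is that the point $v$ is within $e^{-s}$ of $p_{y^-}$. Otherwise $l_{y^-}$ is within $O(e^{-s})$ of the line joining $v$ to an $e^{-2s}$-approximation of $p_{y^-}$. By Lemma \ref{guess} and its dual, both events have probability $o(1)$.

So, outside probability $o(1)$, we have $|v_3|\ge e^{-2s}|v|$ in the frame $\gamma[y^-]$. By reversal, $|v_1|\ge e^{-2s}|v|$ in the frame $\gamma[y^+]$. But passing from $y^-$ to $y^+$ multiplies $|v_3/v_1|$ by $e^{6s}$. This is a contradiction.
\end{proof}

We now apply Corollary \ref{ent} twice, with $r=a$. Let $\Phi(x,x')$ be the joint entropy of $P(x)$ and $P(x')$.

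First condition on $P(y_0)$, and take the pair $(p_{y_0},l_{y_0})$. By \eqref{dict}, the point corresponds to $P(x')$ and the line to $P(x)$. By the dual of Lemma \ref{guess} and Markov's inequality, the hypothesis of the corollary holds for all values of $P(y_0)$ outside a set of probability $o(1)$. Hence
\begin{equation}\label{first}
2\bigl(\Phi(x,x')-\Phi(x)\bigr)\lesssim\Phi(x')-\Phi(y_0).
\end{equation}

Next let $i$ be the time of $x$. Put $p=p(h_i)$ and $q=p(g_i^{-1})$, and let $L$ be the line $pq$. Both $\alpha(h_i)$ and $\alpha(g_i^{-1})=\beta(g_i)$ are $\gtrsim a$. So in the frame $g_i$, the points $p,q$ agree with $\gamma[x]\be_1,\gamma[x]\be_3$ to precision $e^{-a+o(j)}$.

Round $p$ and $L$ to precision $e^{-a}$. Given $g_i$, they correspond to $P(y_1)$ and $P(x')$, by \eqref{dict}. By \eqref{add}, the mutual information of $g_i$ and $h_i$ is $o(j)$. Thus
\[
\Phi(y_1)-\Phi(x)\approx H(p),\qquad\Phi(y_1)-\Phi(x,x')\lesssim H(p\mid L).
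\]
Both hypotheses of Corollary \ref{ent} hold for $(p,L)$. The one on $p$ follows from \eqref{frost}. The one on $L$ follows from the reversal of \eqref{frost}, since $q\in L$. Together with \eqref{first} we obtain
\begin{equation}\label{sub}
\Phi(x)+\Phi(x')-\Phi(y_0)-\Phi(y_1)\gtrsim H(p)-2H(p\mid L)\gtrsim0.
\end{equation}

By reversal, the same combination of values of $\Psi$ is $\gtrsim0$. By \eqref{cut} and Lemma \ref{cusp}, the sum of the two combinations is $\lesssim0$. So equality holds throughout \eqref{sub}. Corollary \ref{ent}(2) now gives $\Phi(y_1)-\Phi(x)\approx H(p)\approx2a$. By duality $\Phi(y_1)-\Phi(x')\approx2a$, and then equality in \eqref{sub} gives $\Phi(x)-\Phi(y_0)\approx2a$. \qed

\section{Length and size}\label{size}

We now prove Theorem \ref{B}. Define the \emph{excess} of $\gamma$ by
\[
\ex(\gamma)=2\sigma(\gamma)-\delta|\gamma|.
\]
Suppose that the theorem fails. Then for a sequence $\ell\to\infty$ there are sets $E_\ell\subset S_\ell$ of size $e^{\delta\ell-o(\ell)}$ on which $\ex\le o(\ell)$. Let $\pi(g)=g\otimes(g^{-1})^t$, so that $\|\pi(g)\|=e^{\sigma(g)}$.

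\begin{lemma}\label{mun}
For every $n\ge2$ there is a probability measure $\mu_n$ on $S_n$ such that
\[
H(\mu_n)\ge\delta n,\qquad\int|\ex|\,d\mu_n\le C\log n,
\]
and $\int2\log\|\pi(\gamma)\|_*\,d\mu_n\ge\delta n$ for every operator norm $\|\cdot\|_*$. In particular, $\int\ex\,d\mu_n\ge0$.
\end{lemma}

\begin{proof}
Cut a uniform element $u\in E_\ell$ into blocks $u_1,u_2,\dots$ of length $n$ and a remainder. Let $h_i$ be the part of $u$ after $u_i$. Let $\mu_n$ be a subsequential limit of the average of the laws of the $u_i$.

The average of $H(u_i\mid h_i)$ is at least $\delta n-o(1)$. This gives the entropy bound. By \eqref{count}, most $u\in E_\ell$ have $2\sigma(u)\ge\delta\ell-o(\ell)$. Submultiplicativity then gives the bound for operator norms.

Fix $h$, let $b$ be uniform in $S_n$, and apply Corollary \ref{straight} to the last $k$ letters of $b$. By Lemma \ref{poly} we get $\Pr(D(b,h)>Ck)\le Cn^4e^{-ck}$. So for small $c'>0$ the mean of $e^{c'D(b,h)}$ is at most $Cn^4$. Apply \eqref{gibbs} with this weight, conditionally on $h_i$. It shows that the expectation of $D(u_i,h_i)$, averaged over $i$, is $O(\log n)$. Since
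\[
\sum_i\sigma(u_i)=\sigma(u)+\sum_iD(u_i,h_i)+O(n),
\]
we get $\int\ex\,d\mu_n\le C\log n$.

Finally, let $\ex^-=\max(0,-\ex)$. The weight $e^{-\delta n+\ex^-}$ is at most $e^{-\delta n}+e^{-2\sigma}$, so its total on $S_n$ is $O(n^2)$. By \eqref{gibbs}, $\int\ex^-d\mu_n\le C\log n$.
\end{proof}

\begin{lemma}\label{unb}
The excess is not bounded above.
\end{lemma}

\begin{proof}
Suppose that it is. Then the matrices $e^{-\delta/2}\pi(s)$, $s\in S$, generate a bounded semigroup. So they all have norm at most $1$ for some operator norm $\|\cdot\|_*$, as in \cite{RS}. Put $\phi=\log\|\pi(\cdot)\|_*=\sigma+O(1)$ and $r=\delta n/2$. Then $\phi\le r$ on $S_n$, and by Lemma \ref{mun} equality holds on the support of $\mu_n$. So the number $N$ of $\gamma\in\Lambda$ with $\phi(\gamma)=r$ is at least $e^{2r}$.

Let $\Sigma_\eta=\{g\in G:|\phi(g)-r|\le\eta\}$, where $e^{-r/3}\le\eta\le1$. In the coordinates $(k,\alpha,\beta,k')$, Haar measure has density $O(e^{2\sigma})$. Where $\alpha\ge\beta$, increasing $\alpha$ by a bounded amount $t$ multiplies $\pi(g)$ by $e^t$, up to a relative error $O(e^{-\alpha})$. So the other coordinates confine $\alpha$ to an interval of length $O(\eta)$. The region $\beta\ge\alpha$ is similar. Hence $\vol\Sigma_\eta\le C\eta re^{2r}$.

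As in \cite{EM}, integrate \eqref{mix} with $E=U_\eta$ over $g\in\Sigma_{C\eta}$. For small $\eta$, each of our $N$ elements contributes $\vol(U_\eta)^2$ to the left side. Thus
\[
N\le C\eta re^{2r}\bigl(1+\eta^{-C}e^{-cr}\bigr).
\]
With $\eta=e^{-c'r}$ and $c'$ small, this is less than $e^{2r}$ for large $n$.
\end{proof}

For $\tau\ge1$ put $W_\tau=e^{-2\sigma+\tau\ex}$, so that $W_1=w$. Let $M_\tau$ be the supremum of $W_\tau(Z\cap\Gamma)$ over all boxes $Z$. By Fact \ref{decode}, $M_\tau^2\le C^\tau M_\tau$. So $M_\tau$ is either infinite or at most $C^\tau$. It is finite for $\tau=1$, and by Lemma \ref{unb} it is infinite for large $\tau$. Since each $Z\cap\Gamma$ is finite, there is a largest $\tau$ with $M_\tau<\infty$. Fix this $\tau$.

For a large number $L$ define
\[
W^K=\min\bigl(W_\tau,\,L^Ke^{-2\sigma}\bigr),\qquad\chi_K=\liminf_{L\to\infty}\frac{\log W^K(B_{KL})}{\log L},
\]
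and put $\chi=\sup_K\chi_K$. Since $B_{KL}$ meets $O(L^2)$ boxes, $\chi\le2$.

For $L/2\le n\le L$ the pair $\mu_n,W_\tau$ satisfies the hypothesis of Lemma \ref{heavy}, with $M=CL^2$. If $K$ is large, the set $\{\tau\ex\le K\log L\}$ has $\mu_n$-measure at least $9/10$. On this set $W^K=W_\tau$. Summing over $n$ gives $\chi_K\ge1/2$ for large $K$. So the next lemma gives a contradiction, and proves Theorem \ref{B}.

\begin{lemma}
For all large $K$ we have $\chi\ge2\chi_K$.
\end{lemma}

\begin{proof}
Fix $\eps>0$, and put $K_1=2K+20$.

\emph{Rare words.} Since $M_\tau<\infty=M_{\tau+\eps}$, there are arbitrarily large integers $b$ for which some set $A=\{\gamma\in Z\cap\Gamma:b\le\ex(\gamma)<b+1\}$ has $W_\tau(A)\ge e^{-2\eps b}$. Fix one such set, with $b$ large in terms of $\eps$.

Multiply $A$ by itself $k$ times with $*$, keeping the most populous box at each stage. We get a set $\mathcal M$, contained in one box, on which $\ex\ge X:=k(b-C)$. The number $\theta=\sum_{u\in\mathcal M}e^{-2\sigma(u)}$ is at least $(ce^{-(\tau+2\eps)b})^k$. Together with $W_\tau(\mathcal M)\le C$, this gives
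\[
e^{-3\eps X}\le\theta e^{\tau X}\le C.
\]
Choose $k$ so that $X=K_1\log L+O(1)$. The elements of $\mathcal M$ then have length $O(\log L)$, and $L^{-O(1)}\le\theta\le CL^{-K_1}$. From here on, constants may depend on $K$ and $A$.

\emph{Insertion.} To a triple $(g,u,h)\in B_{KL}\times\mathcal M\times B_{KL}$ attach the product $\gamma=(g*u)*h$ and the weight
\[
W^K(g)\,e^{-2\sigma(u)+\tau X}\,W^K(h).
\]
This weight is at most $CW_\tau(\gamma)$, and also at most $CL^{2K}e^{\tau X-2\sigma(\gamma)}$. So it is at most $CW^{K'}(\gamma)$, with $\gamma\in B_{K'L}$, for some $K'$ depending only on $K$. The total weight of all triples is $W^K(B_{KL})^2\,\theta e^{\tau X}$.

Call $\gamma$ \emph{ambiguous} if it arises from two triples whose values of $\kappa(g)$ differ by more than $\log^2L$. By Lemma \ref{basic}(1), every $\gamma$ arises from $O(L^2)$ triples, and an unambiguous one from $O(\log^4L)$ triples.

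\emph{Ambiguous products are rare.} Let $E=\bigcup_{u\in\mathcal M}O_R(u)$, with $R$ a large constant. If $\eta$ is a suitable negative power of $L$, then $O_R(u)U_\eta\subset O_{R+1}(u)$ for $u\in\mathcal M$. Hence $\vol(EU_\eta)\le C\theta$.

Let $\gamma$ arise from $(g,u,h)$, with $g*u=gtu$. Let $y$ be $\kappa(g)$ rounded to the grid, and let $x\in O_{10}(\gamma)$. By parts (1) and (2) of Lemma \ref{basic}, $xe^y$ is at bounded distance from $gt$, and $xe^{y+\kappa(u)}$ is at bounded distance from $gtu$. So $xe^y\in\Lambda E$.

If $\gamma$ is ambiguous, this holds for two grid points $y,y'$ with $|y-y'|\ge\frac12\log^2L$. Fix $y$, $y'$ and the box of $\gamma$. By \eqref{mix}, the corresponding $\gamma$ satisfy
\[
\sum_\gamma e^{-2\sigma(\gamma)}\le C\vol\bigl(\Lambda Ee^{y'-y}\cap\Lambda E\bigr)\le C\theta^2.
\]
There are $O(L^6)$ choices of $y$, $y'$ and the box. So the triples with ambiguous product have total weight at most $CL^{2K+8}e^{\tau X}\theta^2$, which is $o(\theta e^{\tau X})$. The remaining triples give
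\[
W^{K'}(B_{K'L})\ge c\,W^K(B_{KL})^2\,L^{-3\eps K_1}/\log^4L.
\]
Hence $\chi\ge2\chi_K-3\eps K_1$. Let $\eps\to0$.
\end{proof}

\section{Proof of Theorem \ref{nonc}}\label{nc}

We use two remarks on unital subalgebras of $M_3(\Q)$.

\begin{lemma}\label{alg}
Let $R$ be large.
\begin{enumerate}
\item Let $\xi$ be a unit vector. The integer matrices $b$ with $\|b\|\le e^R$ and $|b\xi\times\xi|\le e^{-100R}$ generate a proper subalgebra.
\item A commutative semisimple subalgebra contains $O(R^2)$ elements of $\Lambda$ of norm at most $e^R$, with an absolute constant.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The algebra is spanned by products of at most eight generators. These have norm at most $e^{8R}$, and lie within $O(e^{-93R})$ of a fixed hyperplane of $M_3(\R)$. The determinant of any nine of them is an integer of modulus less than $1$.

(2) Diagonalize the algebra over $\mathbb C$. The logarithms of the moduli of the eigenvalues define a homomorphism from its intersection with $\Lambda$ to $\R^2$. The preimage of a unit ball has bounded size, since only boundedly many integer characteristic polynomials occur.
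\end{proof}

Suppose that Theorem \ref{nonc} fails.

\subsection{A stationary word}

Along a sequence $\ell\to\infty$ there are $e^{\delta\ell-o(\ell)}$ elements $u\in S_\ell$ with $|f(uv)|\le e^{-K_\ell\ell}$, where $K_\ell\to\infty$ and $f,v$ depend on $\ell$. Cut $u=u_1u_2$ in half, and apply Lemma \ref{kst} to the points $u_2v$ and the lines $fu_1$. After renaming $\ell$ and $K_\ell$, and up to duality, we get a set $A\subset S_\ell$ of size $e^{\delta\ell-o(\ell)}$ and a point whose images under $A$ are within $e^{-K_\ell\ell}$ of each other.

By Lemma \ref{alg}, $A^{-1}A$ generates a proper subalgebra which is not a field. A proper subalgebra acting irreducibly on $\Q^3$ is a cubic field. So ours preserves a rational point or line. Using duality again, there are points $\xi,\xi'$ with $u\xi=\xi'$ for all $u\in A$.

Let $X_1\cdots X_\ell$ be a uniform element of $A$, and put
\[
\xi_i=X_{i+1}\cdots X_\ell\,\xi=(X_1\cdots X_i)^{-1}\xi'.
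\]
This is a function of the past, and also a function of the future. Recentre at a uniformly chosen time and take a weak limit. We get a stationary process $(X_i,\xi_i)_{i\in\Z}$ whose subwords are normal forms, with $\xi_{i-1}=X_i\xi_i$. By the chain rule and the upper semicontinuity of conditional entropy,
\begin{equation}\label{full}
H(X_1\mid\xi_0,X_0,X_{-1},\dots)\ge\delta,\qquad H(X_0\mid\xi_0,X_1,X_2,\dots)\ge\delta.
\end{equation}
Each conditioning determines the ergodic component, and in every component both entropies are at most $\delta$. So we may assume that the process is ergodic.

Put $g_n=X_1\cdots X_n$. By Oseledets' theorem $\kappa(g_n)/n$ tends to a constant $\lambda$, and $\lambda\ne0$ by \eqref{count} and \eqref{full}. The exponent of $\xi_0$ under $g_n^{-1}$ cannot be both the largest and the smallest exponent. After reversal, we may assume that it is not the largest.

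Let $\zeta_0$ be the sum of the Oseledets spaces whose exponents are not the largest, and put $\zeta_i=g_i^{-1}\zeta_0$. Then $\zeta_0$ is a point or a line containing $\xi_0$. With probability tending to $1$ it is within $e^{-cn}$ of a function of $g_n$, namely the span of the corresponding singular vectors.

\subsection{A small rational invariant}

Let $n$ be large, $r=\lfloor\log^2n\rfloor$ and $\rho=e^{-\sqrt n}$. Call a point or line \emph{rich} if at least $e^{\delta r/2}$ elements of $B_{2r}$ move it by at most $2\rho$.

\begin{lemma}\label{rich}
With probability $1-o(1)$, one of $\xi_0,\zeta_0$ is rich.
\end{lemma}

\begin{proof}
Let $\hat\zeta$ be the approximation to $\zeta_{2r}$ given by the next $n$ letters. By \eqref{full},
\[
H(g_{2r}\mid\xi_0,\hat\zeta)\ge\delta(2r+n)-\log|S_n|\ge2\delta r-O(\log n).
\]
Given $\xi_0$ and $\hat\zeta$, form the lists $u_1^{-1}\xi_0$ and $u_2\hat\zeta$, for $u_1,u_2\in S_r$. Call an entry \emph{crowded} if at least $e^{\delta r/2}$ entries of its list are within $\rho$ of it. At most $2e^{-\delta r/4}|S_r|^2$ pairs of uncrowded entries are within $\rho^3$ of each other. This follows from Lemma \ref{kst} if $\hat\zeta$ is a line, and is immediate if it is a point.

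By the entropy bound, the two halves of $g_{2r}$ give such a pair with probability $O(\log n/r)=o(1)$. On the other hand, their entries are within $\rho^3$ with probability $1-o(1)$. So one of the two entries is crowded, and then $\xi_r$ or $\zeta_r$ is rich. Now use stationarity.
\end{proof}

For $q=\xi$ or $q=\zeta$, let $\A_i(R)$ be the algebra generated by the integer matrices $b$ with $\|b\|\le e^R$ and $|bq_i\times q_i|\le e^R\rho$. Here $q_i$ is represented by a unit vector; for a line, use $b^t$ and the unit normal. These algebras increase with $R$, and they are proper for $R\le n^{1/4}$. Conjugation by $g_m$ takes $\A_m(R)$ into $\A_0(R+Cm)$, and the inverse conjugation takes $\A_0(R)$ into $\A_m(R+Cm)$.

Fix a small $\eta>0$, and put $R_k=(Cr)^{30^k}$ with $C$ large. The dimension of each algebra can increase at most eight times. So for some $k\le20/\eta$, with probability at least $1-\eta$, we have $\A_0(R_k)=\A_0(R_{k+1})$ for both choices of $q$.

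Put $R=R_k$ and $L=R^{20}$, and let $L\le m\le2L$. With probability at least $1-3\eta$ there is a choice of $q$ for which $q_0$ is rich and
\[
\A_0(R)=g_m\A_m(R)g_m^{-1}.
\]
By richness and Lemma \ref{alg}(2), this algebra is not commutative semisimple. So either it has a nonzero radical, or it is $\Q\times M_2(\Q)$. Let $V_i\subset\Q^3$ be the common kernel of the radical of $\A_i(R)$ in the first case, and of its commutators in the second. Then $V_i$ has dimension $1$ or $2$, and $V_0=g_mV_m$.

The radical is the kernel of the trace form. So $V_i$ is obtained by solving linear equations with integer coefficients of size $e^{O(R)}$. It is therefore given by a primitive vector or covector of norm $e^{O(R)}$.

Fix $\eps>0$, small in terms of $\lambda$. For $L\le m\le2L$, call $u\in S_m$ \emph{good} if:
\begin{enumerate}
\item[(i)] some primitive vector $v$ has $|v|,|u^{-1}v|\le\exp(L^{0.1})$;
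\item[(ii)] $u=u_1u_2$ in $\Gamma$, where $\kappa(u_1)$, $\kappa(u_2)$ and $\kappa(u)/2$ are within $\eps L$ of $m\lambda/2$.
\end{enumerate}
For large $n$, with probability at least $1-4\eta$, the element $g_m$ satisfies (ii) and either (i) or its dual. Also $H(g_m)\ge\delta m$. Apply Lemma \ref{heavy} with $\eta$ small, and sum over $m$. Up to duality, we conclude that
\begin{equation}\label{goodw}
w(\{\text{good elements}\})\ge L^{0.9}
\end{equation}
for arbitrarily large $L$.

\begin{lemma}\label{uniq}
If $u$ is good, then all integer vectors $v$ with $|v|,|u^{-1}v|\le e^{\eps L}$ are parallel.
\end{lemma}

\begin{proof}
Let $\kappa=\kappa(u)$. In the frame $u[\kappa/2]$, the $i$th coordinate of such a vector has modulus at most $e^{\eps L-|\kappa_i|/2}$. Both $|\kappa_1|$ and $|\kappa_3|$ are at least $cL$. So the cross product of two such vectors has norm at most $e^{-c'L}$ in this frame. By (ii) and Lemma \ref{basic}(1), the frame is within $O(\eps L)$ of $u_1\in\Lambda$. Hence the cross product is zero.
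\end{proof}

\subsection{Too many products}

Fix a vector as in (i) for each good element. For good $u_1,\dots,u_4$, with vectors $v_1,\dots,v_4$, form
\[
\gamma=u_1t_1u_2t_2u_3t_3u_4.
\]
Choose the $t_i\in T$ successively by Lemma \ref{basic}(3), so that $\sigma(\gamma)\ge\sum\sigma(u_i)-C$ and $t_iv_{i+1}$ is not parallel to $u_i^{-1}v_i$.

Let $b_i=u_1t_1\cdots u_i$ and $z_i=\kappa(b_i)$, with $z_0=0$, and put $\omega_i=b_iu_i^{-1}v_i$. By Lemma \ref{basic}(1), $d(b_i,\gamma[z_i])=O(1)$. So $\omega_i$ has norm at most $C\exp(L^{0.1})$ in the frames $\gamma[z_{i-1}]$ and $\gamma[z_i]$.

We count the quadruples giving a fixed $\gamma$. First specify $z_1,z_2,z_3$ to within $L^{0.9}$, which can be done in $O(L^{0.6})$ ways. By Lemma \ref{uniq}, this determines each $\omega_i$ up to sign.

In the frame $\gamma[z_i]$ the cross product $\omega_i\times\omega_{i+1}$ has norm at least $c$. So some coordinate of $\omega_i$, and a different coordinate of $\omega_{i+1}$, have moduli with logarithms $O(L^{0.1})$. This determines $z_i$ up to $O(L^{0.1})$. There are thus $O(L^{0.6})$ further choices for the boxes of $b_1,b_2,b_3$. These boxes determine the quadruple up to $O(1)$ possibilities.

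So each $\gamma$ arises $O(L^{1.2})$ times, and \eqref{goodw} gives
\[
w(B_{9L})\ge cL^{3.6-1.2}=cL^{2.4}.
\]
This contradicts Lemma \ref{poly}. Theorem \ref{nonc} is proved, and with it Theorems \ref{A} and \ref{B}. \qed

\end{document}
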